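\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title[Quadratic residues near an irrational multiple of the modulus]{Quadratic residues near an irrational multiple of the modulus and values of Fekete polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every irrational $\alpha$, the Legendre symbols modulo $p$ of the integers next to $\alpha p$ are distributed as independent random signs when $p$ runs through the primes. It follows that Fekete polynomials have a limiting distribution at every point of the unit circle that is not a root of unity.
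\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a large prime, and consider the Legendre symbols modulo $p$ of $k$ consecutive integers $a+1,\dots,a+k$. In 1952, Davenport and Erd\H{o}s \cite{DE} used the fact that these behave like independent random signs, when $a$ is chosen at random modulo $p$, to prove a central limit theorem for short character sums. Much less is known when the position $a$ is prescribed and the average is over $p$. If $a$ is the same for all $p\in[X,2X]$, Konyagin and Shparlinski \cite{KS} proved that there is a non-residue very close to $a$ for almost all $p$, and Munsch, Shparlinski, Sun and Xiao \cite{MSSX} bounded the second moment of the short character sums starting at $a$. Both papers use that $(\frac{a}{p})$ is then a Dirichlet character in $p$.

Fourier analysis leads to a different position, namely $a=\fl{\alpha p}$ for a fixed real $\alpha$. The symbols near $\alpha p$ govern the value of the Fekete polynomial
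\[
F_p(z):=\sum_{n=1}^{p-1}\leg{n}{p}z^n
\]
at $z=e(\alpha):=e^{2\pi i\alpha}$. The distribution of such mixed sums is known when $\alpha$ is random \cite{CGPS,KLM}, and also when $\alpha$ is fixed and the Legendre symbol is replaced by a random character modulo $p$ \cite{BKS} (see also \cite{WX}). In these results the averaging takes place at a single modulus. They leave open the case where $\alpha$ is fixed, the character is quadratic, and only $p$ varies.

For rational $\alpha$, quadratic reciprocity applies, and the symbols are dependent. For example, $\fl{p/2}+1\equiv 1/2$ and $\fl{p/2}+5\equiv 9/2$ have the same symbol for every $p>3$. For irrational $\alpha$, the numerator moves with $p$, so Dirichlet's theorem says nothing. To our knowledge it was not known, even under GRH, that $\fl{\sqrt2\,p}$ is a square modulo $p$ for half of the primes. We solve the problem unconditionally for every irrational $\alpha$.

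\begin{theorem}\label{main}
Let $\alpha$ be irrational, let $j_1,\dots,j_k$ be distinct integers, let $e_1,\dots,e_k\in\{\pm1\}$, and let $I\subset[0,1)$ be an interval. Then the set of primes $p$ such that
\[
\{\alpha p\}\in I\qquad\text{and}\qquad\leg{\fl{\alpha p}+j_i}{p}=e_i\quad\text{for }i=1,\dots,k
\]
has natural density $2^{-k}|I|$.
\end{theorem}

In particular, the first non-residue after $\alpha p$ equals $\fl{\alpha p}+j$ for a proportion $2^{-j}$ of the primes. Our argument gives no rate of convergence.

Let us describe the proof. Fix a non-empty set $J$ of $k$ integers, and put
\[
s(n):=\prod_{j\in J}\leg{\fl{\alpha n}+j}{n}
\]
if $n$ is odd and $\{\alpha n\}\in I$, and $s(n):=0$ otherwise. By Vinogradov's theorem on the equidistribution of $\{\alpha p\}$, Theorem \ref{main} follows from the next result, applied to the non-empty subsets of $\{j_1,\dots,j_k\}$.

\begin{theorem}\label{osc}
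For every irrational $\alpha$, we have $\sum_{X<p\le 2X}s(p)=o(X/\log X)$.
\end{theorem}

The symbol $s(n)$ resembles the spin symbols of Friedlander and Iwaniec \cite{FI} and of Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR}. We take two ideas from those papers: reciprocity turns such a symbol into a Dirichlet character along a line, and primes can be reached through sums of type I and type II.

Two obstacles remain. The symbol $s(n)$ has no twisted multiplicativity, and the resulting character sums are far shorter than the Burgess range. Such sums can be estimated when the modulus is smooth, by the method of Graham and Ringrose \cite{GR}, but this covers only a small proportion of the lines in any one direction. We therefore vary the direction, and prove in Section \ref{sec:cover} that the lines with smooth modulus cover the almost primes evenly. This requires $k$ linear forms to be simultaneously smooth as the direction ranges over a very sparse set, which we establish in Section \ref{sec:smooth} using a concatenation theorem of Tao and Ziegler \cite{TZ}.

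Theorem \ref{main} also shows that the law found by Klurman, Lamzouri and Munsch \cite{KLM} at a random point of the circle holds at each fixed irrational point.

\begin{corollary}\label{fekete}
Let $\alpha$ be irrational, and choose $p$ uniformly at random among the odd primes up to $X$. As $X\to\infty$, the ratio $F_p(e(\alpha))/F_p(e(1/p))$ converges in distribution to
\[
\frac{e(\vartheta)-1}{2\pi i}\sum_{j\in\Z}\frac{\xi_j}{\vartheta-j},
\]
where $\vartheta$ is uniform on $[0,1]$, each $\xi_j$ is uniform on $\{\pm1\}$, and all these variables are independent.
\end{corollary}

\section{Notation}

We keep $\alpha$, $I$ and $J$ fixed and let $X\to\infty$. Implied constants may depend on $J$. The number $0<\varepsilon<1/100$ is fixed, and in Sections \ref{sec:short} and \ref{sec:smooth}--\ref{sec:II} they may also depend on $\varepsilon$. A Jacobi symbol with even denominator is $0$. A non-zero integer is \emph{$y$-smooth} if it has no prime factor greater than $y$, and $\rho$ is Dickman's function. We write $\E$ for an average over a finite set or multiset.

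For a finitely supported $f:\Z\to\R$ and $d\ge2$, the Gowers norm at scale $N$ is given by
\[
\|f\|_{U^d[N]}^{2^d}:=\frac1{N^{d+1}}\sum_{x\in\Z}\sum_{h\in\Z^d}\prod_{\omega\in\{0,1\}^d}f(x+\omega\cdot h).
\]
Suppose $f,b_1,\dots,b_d$ are real functions on a product of $d$ finite sets, $|b_i|\le1$, and $b_i$ does not depend on the $i$th coordinate. Then $d$ applications of Cauchy--Schwarz give
\begin{equation}\label{box}
\Big|\E_x f(x)\prod_{i=1}^d b_i(x)\Big|^{2^d}\le\E_{x^0,x^1}\prod_{\omega\in\{0,1\}^d}f(x_1^{\omega_1},\dots,x_d^{\omega_d}).
\end{equation}

We put $\psi(n,z):=1$ if $n$ has no prime factor less than $z$, and $\psi(n,z):=0$ otherwise. Let $2\le z\le D\le Y^{1/2}$. Then $\sum_{Y<n\le2Y}\psi(n,z)\ll Y/\log z$. The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} provides weights $|\lambda_d|\le1$, supported on $d\le D$, such that $\nu(n):=\sum_{d\mid n}\lambda_d\ge\psi(n,z)$ and
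\begin{equation}\label{fund}
\sum_{Y<n\le2Y}\big(\nu(n)-\psi(n,z)\big)\ll e^{-\log D/\log z}\frac{Y}{\log z}+D.
\end{equation}

\section{The symbol along a line}

Let $\beta\in\R$ and $Y>1$. Usually $(\beta,Y)=(\alpha,X)$, but we will also need $(\beta,Y)=(\alpha m,X/m)$. For $w=(u,v)\in\Z^2$, set
\[
\|w\|:=\max(|v|,\,Y|\beta v-u|),
\]
and let $Q(\beta,Y)$ be the least norm of a non-zero vector. By Minkowski's theorem, $1\le Q(\beta,Y)\le Y^{1/2}$. Since $\alpha$ is irrational, $Q(\alpha,X)\to\infty$. A \emph{direction} is a vector $w=(u,v)$ with $v>0$ and $\gcd(u,v)=1$. There is always a direction of norm $Q(\beta,Y)$, and we call it a \emph{shortest direction}.

Given a direction $w$ and an integer $Y<n\le2Y$, define
\[
q_w(n):=v\fl{\beta n}-un=(\beta v-u)n-v\{\beta n\},\qquad R_w(q):=\prod_{j\in J}(q+jv).
\]
Then $|q_w(n)|\le3\|w\|$ and $\gcd(q_w(n),v)=\gcd(n,v)$. We call the fibre of $q_w$ over $q$ a \emph{line}, and $R_w(q)$ its \emph{modulus}.

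\begin{lemma}\label{line}
Let $w=(u,v)$ be a direction, and let $q$ be coprime to $v$.
\begin{enumerate}
\item For $d\ge1$, the integers $\ell$ with $Y<d\ell\le2Y$, $q_w(d\ell)=q$ and $\{\beta d\ell\}\in I$ have the form $\ell_0+tv$, where $t$ runs over at most $Y/(d\|w\|)+1$ consecutive integers. Increasing $t$ by $1$ adds $du$ to $\fl{\beta d\ell}$.
\item If $q_w(n)=q$, then $\prod_{j\in J}\big(\frac{\fl{\beta n}+j}{n}\big)=\big(\frac{v^kR_w(q)}{n}\big)$.
\item For integers $R\ne0$, $i\ge0$ and $\ell_0$, there is a function $f:\Z\to\{0,\pm1\}$ of period $8$ such that, whenever $\ell_0+tv>0$,
\[
\leg{v^iR}{\ell_0+tv}=f(t)\prod_{p^e\|R,\ p>2}\leg{\ell_0+tv}{p}^e.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions $q_w(n)=q$ and $\{\beta n\}\in I$ are equivalent to $un\equiv-q\pmod v$ and $((\beta v-u)n-q)/v\in I$. The last condition and $Y<n\le2Y$ define an interval of length at most $vY/\|w\|$. This gives (1). Part (2) holds because $v(q+jv)\equiv v^2(\fl{\beta n}+j)\pmod n$ and $\gcd(n,v)=1$. Part (3) follows from quadratic reciprocity, since $\ell\mapsto(\frac v\ell)$ has period $4v$.
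\end{proof}

When there are very few lines, classical results are enough.

\begin{proposition}\label{smallQ}
If $Q:=Q(\alpha,X)\le\exp((\log X)^{2/5})$, then
\[
\sum_{X<p\le2X}s(p)\ll Q^{-1/4}\frac{X}{\log X}.
\]
\end{proposition}

\begin{proof}
Let $w$ be a shortest direction. Only lines with $\gcd(q,v)=1$ and $R_w(q)\ne0$ contribute. On such a line, we sum the character $\chi_q:=\big(\frac{v^kR_w(q)}{\cdot}\big)$ over the primes in an interval and a residue class modulo $v$. Detect the class with characters $\chi$ modulo $v$. The moduli of all the characters $\chi\chi_q$ are at most $\exp(\sqrt{\log X})$. By the prime number theorem for characters and Page's theorem \cite[Chapters 14 and 20]{Dav}, the line contributes $O(X\exp(-c\sqrt{\log X}))$, unless some $\chi\chi_q$ is principal or is induced by one possible exceptional character, which depends only on $X$. As there are $O(Q)$ lines, it remains to treat the excluded ones.

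The odd primes dividing $R_w(q)$ to an odd power are exactly the odd primes that divide the conductor of $\chi\chi_q$ but not $v$. So, on the excluded lines, their product $d\ll Q^k$ takes at most two values. Fix $j_1\in J$. Since $\gcd(q+j_1v,q+jv)$ divides $j-j_1$, the squarefree part of $q+j_1v$ divides $2d\prod_{j\ne j_1}(j-j_1)$. By the divisor bound, there are $O(Q^{2/3})$ excluded lines. By the Brun--Titchmarsh inequality, each contains $O\big(\frac{v}{\varphi(v)}\frac{X}{Q\log X}\big)$ primes, and $v\le Q$.
\end{proof}

\section{Short character sums}\label{sec:short}

The next lemma is a form of the $q$-analogue of van der Corput's method, due to Heath-Brown and to Graham and Ringrose \cite{GR}.

\begin{lemma}\label{GR}
There is $0<\delta<1$, depending only on $k$ and $\varepsilon$, with the following property. Let $\pi\le X$ be an odd prime, and let $P\in\mathbb{F}_\pi[t]$ have degree between $1$ and $k$ and split with distinct roots. Let $y\ge X^\varepsilon$. Suppose $f$ is a product of periodic functions $\Z\to[-1,1]$ whose periods are coprime to $\pi$, are at most $y$, and have product at most $X^{3k}$. If $H\ge yX^\varepsilon$ and $H^2\ge\pi X^\varepsilon$, then
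\[
\sum_{t\in\mathcal{T}}\leg{P(t)}{\pi}f(t)\ll H\pi^{-\delta}
\]
for every set $\mathcal{T}$ of at most $H$ consecutive integers.
\end{lemma}

\begin{proof}
Merge two factors of $f$ whenever the product of their periods is at most $y$. This writes $f=f_1\cdots f_d$ with $1\le d\ll1$, where $f_i$ has a period $r_i\le y$ coprime to $\pi$. Put $K:=\fl{\pi^{\varepsilon/2}}$. Replacing $t$ by $t+\sum r_ih_i$ and averaging over $1\le h_i\le K$ changes the sum by $O(HX^{-\varepsilon/2})$. Call the new sum $S$. Its factor $f_i$ does not depend on $h_i$, so \eqref{box} and H\"older's inequality give
\[
\Big|\frac SH\Big|^{2^d}\le\E_{h^0,h^1}\frac1H\sum_{t\in\mathcal T}\leg{\prod_\omega P(t+\sum_ir_ih_i^{\omega_i})}{\pi}.
\]
The polynomial in the numerator has distinct roots for all but a proportion $O(1/K)$ of the pairs $(h^0,h^1)$. When it does, Weil's bound and completion show that the sum over $t$ is $O(H\pi^{-1/2}+\pi^{1/2}\log\pi)$. The lemma follows.
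\end{proof}

\section{The sieve}

We use the decomposition of Duke, Friedlander and Iwaniec \cite{DFI}, which needs sums of type I almost up to $X^{1/2}$ and sums of type II almost up to $X^{1/3}$. By Proposition \ref{smallQ}, we may assume, here and in Sections \ref{sec:I} and \ref{sec:II}, that $Q:=Q(\alpha,X)>\exp((\log X)^{2/5})$. Fix $0<\eta<\varepsilon$, and set
\begin{gather*}
z:=X^\eta,\qquad\theta:=\eta^{-1}e^{-\varepsilon/\eta},\qquad Z':=X^{1/2-5\varepsilon},\\
Z:=\min\big\{Z',\ \max\big(X^{1/3-4\varepsilon},\,X^{1-2\varepsilon}Q^{-2}\big)\big\}.
\end{gather*}
We will prove the following two estimates.

\begin{proposition}\label{typeI}
There is a constant $C$, depending only on $\varepsilon$ and $J$, such that
\[
\Big|\sum_{X<m\ell\le2X}\psi(\ell,z)s(m\ell)\Big|\le(C\theta+o(1))\frac{X}{m\log X}
\]
for $m=1$, and uniformly for primes $Z\le m<Z'$.
\end{proposition}

\begin{proposition}\label{typeII}
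Uniformly in real numbers $|b_\ell|\le1$, we have
\[
\sum_{z\le p<Z}\ \sum_{X<p\ell\le2X}b_\ell\,\psi(\ell,p)s(p\ell)=o\Big(\frac X{\log X}\Big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{osc}]
Let $\omega^*(n)$ be the number of primes in $[Z,Z')$ dividing $n$. On $(X,2X]$, the function $\psi(n,Z)(1-\omega^*(n))$ is bounded by $2$. It agrees with the indicator of the primes except at products of two primes that are at least $Z'$, and at products of three primes that are at least $X^{1/3-4\varepsilon}$. There are $O(\varepsilon X/\log X)$ such integers, with an absolute constant. By Buchstab's identity, the same function equals
\[
\psi(n,z)-\sum_{\substack{Z\le m<Z'\\ m\text{ prime},\ m\mid n}}\psi(n/m,z)-\sum_{\substack{z\le p<Z\\ p\mid n}}\psi(n/p,p)\big(1-\omega^*(n/p)\big).
\]
Propositions \ref{typeI} and \ref{typeII} now give
\[
\sum_{X<p\le2X}s(p)\ll(\varepsilon+C\theta+o(1))\frac X{\log X}.
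\]
Let $X\to\infty$, then $\eta\to0$, and finally $\varepsilon\to0$.
\end{proof}

\section{Counting lines of smooth modulus}\label{sec:smooth}

This section and the next do not involve residue symbols, and their notation is local. The numbers $\beta$ and $Y$ may depend on $X$ in any way, subject to
\begin{equation}\label{round}
X^{1/2}\le Y\le X,\qquad Q:=Q(\beta,Y)\ge Y^{1/3}X^\varepsilon.
\end{equation}
All estimates are therefore uniform in $\beta$ and $Y$. Set
\[
N:=X^\varepsilon Y/Q,\qquad y:=X^\varepsilon,\qquad\varrho:=\rho(\log N/\log y).
\]
Then $X^\varepsilon Y^{1/2}\le N\le Y^{2/3}$ and $\varrho\ge\rho(1/\varepsilon)$. Our directions will come from the set
\[
\B:=\{(u,v)\in\Z^2:\ N<v\le2N,\ |\beta v-u|\le N/Y\}.
\]
Let $A$ be the set of $y$-smooth integers. For $w=(u,v)\in\B$, put
\[
\sigma_w(q):=\prod_{j\in J}\mathbf 1_A(q+jv),\qquad\Phi_w(q):=(\sigma_w(q)-\varrho^k)\mathbf 1_{|q|\le4N}.
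\]
Note that $|q_w(n)|\le4N$ for every direction $w\in\B$. The goal of this section is the following result.

\begin{proposition}\label{smooth}
We have $\E_{w\in\B}\|\Phi_w\|_{U^3[N]}=o(1)$.
\end{proposition}

The difficulty is that $\B$ may have only about $X^{2\varepsilon}$ elements, so the usual results on linear patterns do not apply directly. We begin with some facts about $\B$.

\begin{lemma}\label{lattice}
There is a basis $w_1=(u_1,v_1)$, $w_2=(u_2,V)$ of $\Z^2$ with $\|w_1\|=Q$ and $V\asymp\|w_2\|\asymp NX^{-\varepsilon}$. Moreover:
\begin{enumerate}
\item $|\B|\sim2N^2/Y$, and translating $\B$ by an integer vector of norm at most $\kappa N$ moves a proportion $O(\kappa)+o(1)$ of it outside $\B$.
\item For each prime $p$, the proportion of $(u,v)\in\B$ with $p\mid uv$ is $O(1/p+X^{-\varepsilon})$.
\item For fixed $\kappa>0$, the set $\B_\kappa$ of directions in $\B$ with $\sum_{p\mid v}1/p\le\kappa$ satisfies $|\B_\kappa|\gg_\kappa|\B|$.
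\end{enumerate}
\end{lemma}

\begin{proof}
By Minkowski's second theorem, there is a basis $w_i=(u_i,v_i)$ with $\|w_1\|=Q$ and $\|w_2\|\ll Y/Q=NX^{-\varepsilon}$. From
\[
1=|\det(w_1,w_2)|\le(|v_1|\|w_2\|+|v_2|Q)/Y
\]
we get $|v_1|Y/Q^2+|v_2|\gg Y/Q$. Replacing $w_2$ by $\pm w_2\pm\lceil Y/Q^2\rceil w_1$ with suitable signs gives the required basis.

In the coordinates $(v,Y(\beta v-u))$, the set $\B$ consists of the points in an $N\times2N$ rectangle of a lattice with covolume $Y$ and a fundamental domain of diameter $O(NX^{-\varepsilon})$. This proves (1), and shows that $\B$ is equidistributed modulo any fixed integer.

If $w=x_1w_1+x_2w_2\in\B$, taking determinants gives $x_1\ll N/Q$ and $x_2\ll X^\varepsilon\le N/Q$. This box has $O(|\B|)$ points, and $u$ and $v$ are primitive linear forms in $(x_1,x_2)$, so (2) follows. The same box shows that $\gcd(u,v)$ has a prime factor greater than a fixed $z_0$ for a proportion $O(1/z_0)+o(1)$ of $\B$. By (2), the inequality $\sum_{p\mid v,\,p>z_0}1/p>\kappa$ holds for a proportion $O(1/(\kappa z_0))+o(1)$. On the other hand, $v$ has no prime factor up to $z_0$ for a proportion $\gg1/\log z_0$. Taking $z_0$ large proves (3).
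\end{proof}

We need two results from the literature. The first is the Gowers uniformity of the smooth numbers. It follows by applying Lachand's asymptotic formula for smooth values of linear forms \cite{Lac} to the forms $x+\omega\cdot h$. It is also a consequence of the structure theorem of Frantzikinakis and Host \cite[Theorem 2.1]{FH}.

\begin{theorem}\label{lachand}
Fix $d\ge2$ and a real number $r\ge1$. Let $g$ be the indicator of the $M^{1/r}$-smooth integers minus $\rho(r)$, restricted to $[1,M]$. Then $\|g\|_{U^d[M]}\to0$ as $M\to\infty$.
\end{theorem}

By continuity of $\rho$, this is uniform for bounded $r$.

A \emph{progression of rank $r$} is a multiset $\mathcal P=\{t_1a_1+\dots+t_ra_r:|t_i|\le L_i\}$, where $a_i,t_i\in\Z$. We obtain $\gamma\mathcal P$ by replacing each $L_i$ with $\gamma L_i$. For a real function $g$ on $\Z/M\Z$, put
\[
\|g\|_{d,\mathcal P}^{2^d}:=\E_{x\in\Z/M\Z}\ \E_{h^0,h^1\in\mathcal P^d}\prod_{\omega\in\{0,1\}^d}g(x+h_1^{\omega_1}+\dots+h_d^{\omega_d}).
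\]
The second result is a special case of the Bessel inequality of Tao and Ziegler \cite[Theorem 1.23]{TZ}.

\begin{theorem}\label{concat}
For all $d,r\ge1$ and $\delta>0$, there is $0<\gamma<1$ with the following property. Let $(\mathcal P_i)$ be a finite family of progressions of rank at most $r$, and let $g:\Z/M\Z\to[-1,1]$. If $\E_i\|g\|_{d,\mathcal P_i}\ge\delta$, then $\E_{i,j}\|g\|_{2d-1,\,\gamma\mathcal P_i+\gamma\mathcal P_j}\ge\gamma$.
\end{theorem}

As in \cite{Kat,MRT}, we use the Tur\'an--Kubilius inequality to remove a small prime factor $p$ and pass to a lower scale. The new point is that $\B$ has rank two. Because of this, different primes $p$ produce different progressions at the lower scale, and boundedly many of these fill out an interval.

\begin{proof}[Proof of Proposition \ref{smooth}]
By telescoping, $\Phi_w(q)$ is a sum of $k$ terms, each supported on $|q|\le4N$ and of the form
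\[
g(q+j_0v)\prod_{j\in(J\cup\{0\})\setminus\{j_0\}}g_j(q+jv).
\]
Here $j_0\in J$, $g(x)=(\mathbf 1_A(x)-\varrho)\mathbf 1_{|x|\le C_0N}$ with $C_0=4+2|j_0|$, and the functions $|g_j|\le1$ do not depend on $w$. Expand the eighth power of the norm of such a term, and put $x=q+j_0v$. It then suffices to prove that
\[
\Lambda:=\frac1N\sum_xg(x)D(x)=o(1),\qquad\text{where}\quad D(x):=\E_{\mathbf h}\prod_{i=1}^db_i(x+l_i(\mathbf h)).
\]
In this formula, $\mathbf h=(v,h_1,h_2,h_3)$ with $(u,v)\in\B$ and $|h_i|\le8N$, the $l_i$ are fixed non-zero integral linear forms, and $|b_i|\le1$. Suppose instead that $|\Lambda|\ge\delta>0$ along a sequence of $X$.

\emph{Step 1: passing to a lower scale.} Choose $\kappa>0$ and $0<\tau<\varepsilon/3$ small in terms of $\delta$. Then choose $\tau'>0$ so small that $\Sigma:=\sum_{X^{\tau'}<p\le X^\tau}1/p$ is large in terms of $\delta$. The Tur\'an--Kubilius inequality gives
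\[
\Lambda=\frac1\Sigma\sum_{X^{\tau'}<p\le X^\tau}\frac{\Lambda_p}p+O(\Sigma^{-1/2}),\qquad\Lambda_p:=\frac pN\sum_xg(px)D(px)\ll1.
\]
Hence the primes with $|\Lambda_p|\ge\delta/2$ have reciprocal sum at least $1$, so there are at least $X^{\tau'}$ of them. At most $1/\tau'$ of them divide $V$. We can therefore find $X^{\tau'}\le P\le X^\tau$ and a set $\mathcal S\subset(P,(1+\kappa)P]$ of such primes, none dividing $V$, with $|\mathcal S|\to\infty$.

Put $N':=N/P$ and
\[
g'(x):=\big(\mathbf 1_A(x)-\rho(\log N'/\log y)\big)\mathbf 1_{|x|\le C_0N'}.
\]
We have $\mathbf 1_A(px)=\mathbf 1_A(x)$, and $\rho$ is Lipschitz. Thus, for $p\in\mathcal S$,
\begin{equation}\label{lower}
\Big|\frac1{N'}\sum_xg'(x)D(px)\Big|\ge\frac\delta2-O(\kappa+\tau)\ge\frac\delta4.
\end{equation}

\emph{Step 2: a progression for each prime.} For $p\in\mathcal S$, choose $0\le x_p<p$ such that $a_p:=(x_pV+v_1)/p$ is an integer. Fix an integer $c\ge1$ and vectors $\mathbf z_i\in\Z^4$ with $l_i(\mathbf z_i)=-c$ for all $i$. Put $L:=\kappa N'/V$, so that $L\gg\kappa X^\varepsilon/P$ and $L/P\to\infty$. Let
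\[
\mathcal P_p:=\{c(ta_p+t'V):\ |t|,|t'|\le L\}.
\]
If $n=ta_p+t'V$ with $|t|,|t'|\le L$, then $pn$ is the second coordinate of the vector $t(x_pw_2+w_1)+t'pw_2$, which has norm $O(\kappa N)$. Take $d$ such numbers $n_1,\dots,n_d$, and substitute
\[
x\mapsto x+c\sum_in_i,\qquad\mathbf h\mapsto\mathbf h+p\sum_in_i\mathbf z_i
\]
in \eqref{lower}. By Lemma \ref{lattice}(1), this costs $O(\kappa)+o(1)$. After the substitution, the argument $px+l_i(\mathbf h)$ of $b_i$ does not depend on $n_i$. We average over the $n_i$, and apply \eqref{box} and H\"older's inequality in $x$ to obtain
\[
\frac1{N'}\sum_x\E_{h^0,h^1\in\mathcal P_p^d}\prod_\omega g'(x+h_1^{\omega_1}+\dots+h_d^{\omega_d})\gg\delta^{2^d}.
\]

\emph{Step 3: concatenation.} From now on, constants may depend on $\delta$, $\kappa$, $\tau$ and $\tau'$. Let $r\ge1/\tau'$ be a fixed power of $2$. View $g'$ as a function on $\Z/M\Z$, where $M\asymp N'$ is large enough that no wrap-around occurs below. Apply Theorem \ref{concat} a total of $\log_2r$ times. Since $|\mathcal S|\to\infty$, we find constants $d'$ and $\gamma>0$, and distinct primes $p_1,\dots,p_r\in\mathcal S$, such that
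\begin{equation}\label{big}
\|g'\|_{d',\mathcal P}\gg1,\qquad\mathcal P:=\gamma\mathcal P_{p_1}+\dots+\gamma\mathcal P_{p_r}.
\end{equation}

We claim that a random element $c(\sum t_ia_{p_i}+V\sum t_i')$ of $\mathcal P$ takes any given value with probability $O(1/N')$. Put $\Pi:=p_1\cdots p_r\ge X\ge V$. We have $p_ia_{p_i}\equiv v_1\pmod V$ and $\gcd(v_1\Pi,V)=1$. So the value of the element determines $\sum t_i\Pi/p_i$ modulo $V$. When each $t_i$ runs over $p_i$ consecutive integers, this sum takes $\Pi$ distinct values in an interval of length $r\Pi$. At most $r\Pi/V+1$ of them lie in a given class modulo $V$. Since $L/P\to\infty$, the congruence holds with probability $O(1/V)$. Given all the other variables, at most one value of $t_1'$ is possible. The probability is therefore $O(1/(VL))=O(1/N')$, as claimed.

For $h\in\Z^{d'}$, let $G(h):=\frac1{N'}\sum_x\prod_\omega g'(x+\omega\cdot h)$. By Cauchy--Schwarz and the claim,
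\[
\|g'\|_{d',\mathcal P}^{2^{d'+1}}\ll\E_{h^0,h^1\in\mathcal P^{d'}}G(h^1-h^0)^2\ll\frac1{N'^{d'}}\sum_hG(h)^2=\|g'\|_{U^{d'+1}[N']}^{2^{d'+1}}.
\]
The right side is $o(1)$ by Theorem \ref{lachand}, applied separately to positive and negative arguments. This contradicts \eqref{big}.
\end{proof}

\section{Covering by lines of smooth modulus}\label{sec:cover}

We keep the notation of Section \ref{sec:smooth}. The next proposition allows us to ignore every line whose modulus is not smooth.

\begin{proposition}\label{cover}
Assume \eqref{round}, and fix $\eta,\theta_0>0$. Let $f$ be a real function on $(Y,2Y]$ with $|f(n)|\le\psi(n,X^\eta)$. Suppose that
\[
\Big|\sum_nf(n)\sigma_w(q_w(n))\Big|\le\theta_0\frac Y{\log X}
\]
for all but $o(|\B|)$ of the directions $w\in\B$. Then $|\sum_nf(n)|\le(\varrho^{-k}\theta_0+o(1))Y/\log X$.
\end{proposition}

Put $T:=Y/N$. Then $T\ge X^{1/6}$, $T^2\ge N$ and $N/T\ge X^{2\varepsilon}$. We first show that a uniform function has small averages along most long progressions.

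\begin{lemma}\label{progressions}
Let $\Psi:\Z\to[-1,1]$ be supported on $[-4N,4N]$. For fixed $0<\gamma<1$,
\[
\Big(\E_{|\Delta|\le4N/T}\,\frac1N\sum_q\big|\E_{|t|\le T}\Psi(q+t\Delta)\big|^2\Big)^2\ll\gamma+\gamma^{-2}\|\Psi\|_{U^2[N]}^2+o(1).
\]
\end{lemma}

\begin{proof}
Let $K_\Delta(x):=|\E_te(xt\Delta)|^2$. By Parseval and Cauchy--Schwarz, the left side is
\[
\ll\E_{\Delta,\Delta'}\frac1N\int_0^1|\widehat\Psi(x)|^2K_\Delta(x)K_{\Delta'}(x)\,dx.
\]
The pairs with $|\Delta|<\gamma N/T$ or $\gcd(\Delta,\Delta')>1/\gamma$ contribute $O(\gamma)+o(1)$. For any other pair, $\int_0^1K_\Delta K_{\Delta'}$ is the probability that $\Delta(t_1-t_2)=\Delta'(t_3-t_4)$. This equation makes $t_3-t_4$ a multiple of a fixed integer of size at least $\gamma^2N/T$, and then determines $t_1-t_2$. As $T^2\ge N$, the probability is $O(\gamma^{-2}/N)$. Finally, $|\widehat\Psi(x)|\ll N\|\Psi\|_{U^2[N]}$.
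\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
Fix small numbers $\eta_1\le\eta$ and $\kappa$, and put $z_1:=X^{\eta_1}$. Implied constants in this proof do not depend on $\eta_1$ or $\kappa$. We have
\[
\varrho^k\sum_nf(n)=\E_{w\in\B_\kappa}\sum_nf(n)\sigma_w(q_w(n))-\sum_nf(n)\,\E_{w\in\B_\kappa}\Phi_w(q_w(n)).
\]
The first term is at most $(\theta_0+o(1))Y/\log X$ in absolute value, by Lemma \ref{lattice}(3). We will prove that
\begin{equation}\label{variance}
\sum_{Y<n\le2Y}\psi(n,z_1)\big|\E_{w\in\B_\kappa}\Phi_w(q_w(n))\big|^2\ll\big(\kappa+e^{-1/(10\eta_1)}+o(1)\big)^{1/2}\frac Y{\eta_1\log X}.
\end{equation}
The proposition then follows from Cauchy--Schwarz, on taking first $\eta_1$ and then $\kappa$ small.

The left side of \eqref{variance} is the average over $w,w'\in\B_\kappa$ of
\[
S:=\sum_n\psi(n,z_1)\Phi_w(q_w(n))\Phi_{w'}(q_{w'}(n)).
\]
Identify $n$ with the integer point $(\fl{\beta n},n)$ of the convex set
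\[
\Omega:=\{(a,n)\in\R^2:\ Y<n\le2Y,\ 0\le\beta n-a<1\}.
\]
Write $w'=(u',v')$ and $\Delta:=vu'-uv'$. Two points in a fibre of $q_{w'}$ differ by $tw'$ with $|t|\le T$. Cauchy--Schwarz over these fibres gives
\[
S^2\ll N\sum_{|t|\le T}\sum_q\Phi_w(q)\Phi_w(q+t\Delta)\,r(q,t),
\]
where $r(q,t)$ is the sum of $\psi(n,z_1)\psi(n+tv',z_1)$ over the integer points of $\Omega\cap(\Omega-tw')$ with $va-un=q$. The term $t=0$ contributes $O(NY)$.

Let $\mu(q,t)\le T$ be the length of this slice of $\Omega\cap(\Omega-tw')$, in units of $w$. By convexity, $q\mapsto\mu(q,t)$ has total variation at most $2T$. On the slice, $n$ runs over $\mu(q,t)+O(1)$ consecutive terms of a progression modulo $v$. If $\gcd(q(q+t\Delta),v)=1$ and $t\ne0$, the fundamental lemma in dimension two, with level $X^{1/10}$, gives
\[
r(q,t)=\mu(q,t)\,\mathfrak S(t)\big(1+O(e^{-1/(10\eta_1)})\big)+O(X^{1/8}),
\]
where
\[
\mathfrak S(t):=\prod_{p<z_1,\ p\nmid v}\Big(1-\frac{2-\mathbf 1_{p\mid tv'}}p\Big)\ll\frac{|t|}{\varphi(|t|)}\frac1{(\log z_1)^2}.
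\]
Since $w\in\B_\kappa$, the coprimality condition fails for only $O(\kappa N)$ values of $q$, and for these the same expression is an upper bound.

Split $[-4N,4N]$ into $\lceil1/\kappa\rceil$ equal intervals $\mathcal I$, and replace $\mu(\cdot,t)$ by a constant on each. The errors, summed over $q$, are $O(\kappa NT)$. Using $NT=Y$ and $\sum_{t\le T}(t/\varphi(t))^2\ll T$, we obtain
\[
S^2\ll\frac{Y^2}{(\log z_1)^2}\Big(\kappa+e^{-1/(10\eta_1)}+o(1)+\sum_{\mathcal I}E_{\mathcal I}^{1/2}\Big),
\]
where
\[
E_{\mathcal I}:=\E_{|t|\le T}\Big|\frac1N\sum_{q\in\mathcal I}\Phi_w(q)\Phi_w(q+t\Delta)\Big|^2\le\frac1{N^2}\sum_{|h|\le8N}\sum_{|q|\le4N}\big|\E_{|t|\le T}\Psi_h(q+t\Delta)\big|
\]
and $\Psi_h(q):=\Phi_w(q)\Phi_w(q+h)$.

For fixed $w$, the map $w'\mapsto\Delta$ is injective on $\B$, and $|\Delta|\le4N/T$. Also $|\B_\kappa|\gg_\kappa N/T$. So Lemma \ref{progressions} applies to the average over $w'$. Since $\frac1N\sum_h\|\Psi_h\|_{U^2[N]}^4=\|\Phi_w\|_{U^3[N]}^8$, Proposition \ref{smooth} shows that the average of $E_{\mathcal I}$ over $w$ and $w'$ is $o(1)$. This proves \eqref{variance}.
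\end{proof}

\section{Sums of type I}\label{sec:I}

We return to $Q=Q(\alpha,X)$ and prove Proposition \ref{typeI}. We begin with a reduction for $(\beta,Y)=(\alpha,X)$ that will also serve for the sums of type II.

If $Q\ge X^{1/3+\varepsilon}$, let $w$ be any direction in $\B$, and put $y:=X^\varepsilon$. Otherwise let $w$ be a shortest direction, and put $y:=QX^\varepsilon$. In the second case, every non-zero modulus $R_w(q)$ is $y$-smooth. In both cases,
\begin{equation}\label{room}
\|w\|>\exp((\log X)^{2/5})\qquad\text{and}\qquad Z\|w\|y\le X^{1-\varepsilon}.
\end{equation}

Let $\pi_0:=\exp((\log X)^{1/5})$. Call $q$ \emph{regular} if it is coprime to $v$ and some prime $\pi(q)>\pi_0$ divides $R_w(q)$ exactly once. Fix $j\in J$. If $q$ is coprime to $v$ but not regular, then $q+jv$ is zero, or $\pi_0$-smooth, or divisible by the square of a prime greater than $\pi_0$. There are $O(x\exp(-\frac{\log x}{2\log\pi_0}))$ integers up to $x$ that are $\pi_0$-smooth. Hence these lines contain $O(X\pi_0^{-1/2})$ integers in total. In addition, only $o(X/\log X)$ integers $n$ with $\psi(n,z)=1$ have a factor in common with $v$.

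Define $c(n):=s(n)$ if $X<n\le2X$ and $q_w(n)$ is regular with $y$-smooth modulus, and $c(n):=0$ otherwise. The remarks above, together with Proposition \ref{cover} in the first case, prove the following lemma.

\begin{lemma}\label{reduce}
Fix $\theta_0>0$, and let $f$ be real with $|f(n)|\le\psi(n,z)$. If $|\sum_nf(n)c(n)|\le\theta_0X/\log X$ for every $w$ as above, then
\[
\Big|\sum_{X<n\le2X}f(n)s(n)\Big|\le\big(\rho(1/\varepsilon)^{-k}\theta_0+o(1)\big)\frac X{\log X}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{typeI} for $m=1$]
By \eqref{fund} with $D=X^\varepsilon$,
\[
\sum_n\psi(n,z)c(n)=\sum_{d\le X^\varepsilon}\lambda_d\sum_\ell c(d\ell)+O\Big(\frac{\theta X}{\log X}\Big).
\]
Split the inner sum among the $O(\|w\|)$ lines. By Lemma \ref{line} and \eqref{room}, we can apply Lemma \ref{GR} on each line, with $\pi=\pi(q)$, $P(t)=\ell_0+tv$ and $H=X/(d\|w\|)+1$. The inner sum is therefore $O(X\pi_0^{-\delta}/d)$. Now apply Lemma \ref{reduce}.
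\end{proof}

For large $m$, the multiples of $m$ on these lines are too few. We choose new directions adapted to $m$, and obtain the cancellation from the character modulo $m$.

\begin{proof}[Proof of Proposition \ref{typeI} for prime $m$]
Let $Z\le m<Z'$. From now on, norms and lines refer to $(\beta,Y):=(\alpha m,X/m)$. Put $Q':=Q(\beta,Y)$. If $\{\beta\ell\}\in I$, then
\[
s(m\ell)=\prod_{j\in J}\leg{\fl{\beta\ell}+j}{m}\prod_{j\in J}\leg{\fl{\beta\ell}+j}{\ell}.
\]

If $Q'\ge Y^{1/2}X^{-2\varepsilon}$, then \eqref{round} holds. Put $y:=X^\varepsilon$, and let $w\in\B$ be any direction with $m\nmid u$. By Lemma \ref{lattice}(2), this excludes $o(|\B|)$ directions.

If $Q'<Y^{1/2}X^{-2\varepsilon}$, let $w$ be a shortest direction, and put $y:=Q'X^\varepsilon$. Then every non-zero modulus is $y$-smooth. Since $Z<Z'$, we have $m\ge X^{1-2\varepsilon}Q^{-2}$, and so $Q'<Q$. It follows that $m\nmid u$, for otherwise $(u/m,v)$ would have norm $Q'$ with respect to $(\alpha,X)$.

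In both cases,
\begin{equation}\label{room2}
\|w\|\le2Y^{1/2}X^{3\varepsilon}\qquad\text{and}\qquad\|w\|y\le YX^{-2\varepsilon}.
\end{equation}
The integers $\ell$ with $\psi(\ell,z)=1$ and $\gcd(\ell,v)>1$ are negligible. For the other $\ell$, the symbol vanishes on lines of modulus $0$. By Proposition \ref{cover} in the first case, it is therefore enough to show that the lines with $\gcd(q,v)=1$ and $y$-smooth modulus contribute $O(\theta Y/\log X)$. We may discard the $O(\|w\|/m)$ such lines with $m\mid R_w(q)$, as they contain $O(Y/m)$ integers. By \eqref{fund} with $D=X^\varepsilon$, we may also replace $\psi(\ell,z)$ with $\sum_{d\mid\ell}\lambda_d$.

Fix $d\le X^\varepsilon$ and one of the remaining lines. By Lemma \ref{line}, the sum of $s(m\ell)$ over the multiples $\ell$ of $d$ on this line has the shape in Lemma \ref{GR}, with
\[
\pi=m,\qquad P(t)=\prod_{j\in J}(a_0+dut+j),\qquad H=\frac Y{d\|w\|}+1,
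\]
for some integer $a_0$. The roots of $P$ are distinct because $m$ is large and $m\nmid du$. By \eqref{room2} and $m<Z'$, we have $H\ge yX^\varepsilon$ and $H^2\ge YX^{-8\varepsilon}/4\ge mX^\varepsilon$. So the sum is $O(Hm^{-\delta})$. Adding over the lines and over $d$ gives $O(Ym^{-\delta}\log X)$, which is acceptable.
\end{proof}

\section{Sums of type II}\label{sec:II}

Let $w$, $y$ and $c(n)$ be as at the start of Section \ref{sec:I}. In place of twisted multiplicativity, we use the following observation. When $\ell$ moves in steps of $v$, the numbers $m\ell$ and $m'\ell$ both move along lines in the direction $w$, and these two lines rarely carry the same character.

\begin{lemma}\label{bilinear}
For $1\le M\le Z$ and complex numbers $|a_m|,|b_\ell|\le1$, we have
\[
\sum_{M<m\le2M}\sum_\ell a_mb_\ell\,c(m\ell)\ll X\big(\pi_0^{-\delta/2}+M^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
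By Cauchy--Schwarz, it suffices to prove
\begin{equation}\label{corr}
\sum_{M<m,m'\le2M}\Big|\sum_\ell c(m\ell)c(m'\ell)\Big|\ll MX\pi_0^{-\delta}+X.
\end{equation}
Only $m$ and $m'$ coprime to $v$ contribute. Write $a=\fl{\alpha m\ell}$, $a'=\fl{\alpha m'\ell}$, $q=q_w(m\ell)$ and $q'=q_w(m'\ell)$. For bounded integers $j$ and $j'$, we have
\begin{equation}\label{E}
m'(q+jv)-m(q'+j'v)=vE,\qquad E:=m'(a+j)-m(a'+j')\ll M.
\end{equation}
Taking $j=j'=0$ shows that $m$, $m'$ and $q$ determine $q'$ modulo $v$ and up to an error $O(v)$. So, for fixed $m$ and $m'$, there are $O(\|w\|)$ possible pairs $(q,q')$. We split the sum over $\ell$ accordingly.

Suppose first that $\pi(q)\nmid R_w(q')$. By Lemma \ref{line}, the corresponding $\ell$ have the form $\ell_0+tv$, with $t$ in an interval of at most $H=X/(M\|w\|)+1$ integers. The summand is a constant in $\{0,\pm1\}$ times
\[
\leg{v^{2k}R_w(q)R_w(q')}{\ell_0+tv}.
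\]
The prime $\pi(q)\le y$ divides the numerator exactly once. By \eqref{room} and Lemma \ref{GR}, the sum is $O(H\pi_0^{-\delta})$. These pairs contribute $O(MX\pi_0^{-\delta})$ to \eqref{corr}.

We now count the triples $(m,m',\ell)$ with $c(m\ell)c(m'\ell)\ne0$ and $\pi(q)\mid R_w(q')$. There are $O(X)$ choices of $(m,\ell)$. Each determines $\pi(q)$ and the $j\in J$ with $\pi(q)\mid q+jv$. If $\pi(q)\mid q'+j'v$, then $\pi(q)\mid E$ by \eqref{E}, so $E$ takes $O(M/\pi_0+1)$ values. Since $s(m\ell)\ne0$, the integer $a+j$ is coprime to $m$. The congruence $E\equiv m'(a+j)\pmod m$ then leaves at most one $m'\in(M,2M]$ for each $E$. There are thus $O(MX/\pi_0+X)$ triples, which proves \eqref{corr}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typeII}]
Put
\[
f(n):=\sum_{z\le p<Z,\ p\mid n}b_{n/p}\,\psi(n/p,p).
\]
Only the least prime factor $P^-(n)$ of $n$ can contribute, so $|f(n)|\le\psi(n,z)$. For $1<\ell\le2X$, we separate the variables by writing
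\[
\psi(\ell,p)=\int_0^1e\big(x(P^-(\ell)-p)\big)\sum_{0\le h\le2X}e(-xh)\,dx.
\]
The sum over $h$ has $L^1$-norm $O(\log X)$. After a dyadic decomposition in $p$, Lemma \ref{bilinear} gives
\[
\sum_nf(n)c(n)\ll X(\log X)^2\big(\pi_0^{-\delta/2}+z^{-1/2}\big).
\]
Lemma \ref{reduce} now applies with every $\theta_0>0$.
\end{proof}

This completes the proofs of Theorems \ref{osc} and \ref{main}.

\section{Values of Fekete polynomials}

To deduce Corollary \ref{fekete}, we must show that the symbols far from $\alpha p$ matter little. We combine a sieve with Burgess's bound, as is done in \cite{MSSX} for a position independent of $p$. Burgess's bound \cite{Bur} states that a non-principal character to a squarefree modulus $R$ has sum $O_{r,\epsilon}(H^{1-1/r}R^{(r+1)/(4r^2)+\epsilon})$ over any $H$ consecutive integers, for all $r\ge1$ and $\epsilon>0$. We also use that a non-constant arithmetic progression with $K$ terms contains $O(K^{3/4})$ squares, a weak form of the theorem of Bombieri, Granville and Pintz \cite{BGP}.

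\begin{lemma}\label{tail}
There is an absolute $\delta_0>0$ such that, for $1\le K\le X^{1/3}$ and any set $\mathcal K$ of integers $j$ with $K<|j|\le2K$,
\[
\sum_{X<p\le2X}\Big|\sum_{j\in\mathcal K}\frac1j\leg{\fl{\alpha p}+j}{p}\Big|^2\ll K^{-1/4}\frac X{\log X}+X^{1-\delta_0}.
\]
\end{lemma}

\begin{proof}
Let $w$ be a shortest direction for $(\alpha,X)$, with norm $Q\le X^{1/2}$. Take $\nu$ from \eqref{fund} with $z=X^{1/1000}$ and $D=X^{1/100}$. The left side is at most
\[
\sum_{\gcd(q,v)=1}\ \sum_{j,j'\in\mathcal K}\frac1{jj'}\sum_{q_w(n)=q}\nu(n)\leg{(q+jv)(q+j'v)}{n}.
\]
Terms with numerator $0$ vanish. For given $q$ and $j$, there are $O(K^{3/4})$ values of $j'$ for which the numerator is $\pm1$ or $\pm2$ times a non-zero square. Since $\nu\ge0$, these terms contribute $O(K^{-1/4}X/\log X)$.

For the other terms, expand $\nu$, apply Lemma \ref{line} with $I=[0,1)$, and split $t$ into classes modulo $8$. We obtain sums of non-principal characters to squarefree moduli of size $O(K^2Q^2)=O(X^{5/3})$. They have length at most $H=X/(dQ)+1$, and $H\ge X^{49/100}$. As $49/100>5/12$, Burgess's bound saves a fixed power of $X$ over $H$. Summing over $d$, $q$, $j$ and $j'$ finishes the proof.
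\end{proof}

\begin{proof}[Proof of Corollary \ref{fekete}]
It is enough to consider $X<p\le2X$. Put $\vartheta_p:=\{\alpha p\}$. Since $F_p(e(b/p))=(\frac bp)F_p(e(1/p))$, Fourier inversion modulo $p$ gives the interpolation formula of \cite{CGPS},
\[
\frac{F_p(e(\alpha))}{F_p(e(1/p))}=\sum_{|j|<p/2}\leg{\fl{\alpha p}+j}{p}\frac{e(\vartheta_p)-1}{p\,\big(e((\vartheta_p-j)/p)-1\big)}.
\]
For $|j|\ge2$, the coefficients are $O(1/|j|)$, and their successive differences are $O(1/j^2)$. By Burgess's bound modulo $p$ and partial summation, the terms with $|j|>X^{1/3}$ contribute $o(1)$.

For $|j|\le X^{1/3}$, the coefficient is
\[
\frac{e(\vartheta_p)-1}{2\pi i(\vartheta_p-j)}+O(1/p),
\]
and $1/(\vartheta_p-j)=-1/j+O(1/j^2)$ when $|j|\ge2$. Fix $K_0\ge2$. By Lemma \ref{tail} and a dyadic decomposition, the terms with $K_0<|j|\le X^{1/3}$ have root mean square $O(K_0^{-1/8})+o(1)$ over $p$. By Theorem \ref{main}, the sum of the terms with $|j|\le K_0$ converges in distribution to
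\[
\frac{e(\vartheta)-1}{2\pi i}\sum_{|j|\le K_0}\frac{\xi_j}{\vartheta-j}.
\]
These partial sums converge in $L^2$ as $K_0\to\infty$, which proves the corollary.
\end{proof}

\end{document}
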